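\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\def\BZ{\mathbb Z}
\def\C{\mathcal C}
\def\G{\mathcal G}
\def\DC{\mathcal{DC}}
\def\DG{\mathcal{DG}}
\def\bd{\partial}
\def\sub{\subset}
\def\om{\omega}
\def\ti{\tilde}

\begin{document}

\title{The double concordance group of knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the smooth double concordance group: it is the fiber product of
the concordance group and the algebraic double concordance group over Levine's
algebraic concordance group. The same invariants classify knots up to the
equivalence relation generated by invertible concordance. As a consequence, a
conjecture of Meier is false. The proof applies a splitting argument of
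Garoufalidis and Levine to clover surgeries on the bands of a Seifert surface.
\end{abstract}

\keywords{Double concordance, invertible concordance, Seifert form, clovers}

\maketitle

\section{Introduction}

\subsection{History}

R. Fox \cite{Fo} asked which knots in $S^3$ are {\em doubly slice}, that is,
occur as the equatorial cross-section of an unknotted $2$-sphere in $S^4$.
Following Sumners and Stoltzfus \cite{Su,St}, call $K_0$ and $K_1$ {\em doubly
concordant} if $K_0\sharp J_0=K_1\sharp J_1$ for some doubly slice knots
$J_0,J_1$. The equivalence classes $[K]$ form an abelian group $\DC$ under
connected sum, which maps onto the concordance group $\C$. Our concern is how
much more $\DC$ knows than $\C$. Everything is smooth and oriented unless we
say otherwise, and $-K$ is the reversed mirror image of $K$.

Here is what is known. A {\em Seifert form} is a lattice $V$ with a bilinear
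form $A$ such that $\om=A-A^T$ is unimodular. A {\em Lagrangian} is a direct
summand of half the rank on which $A$ vanishes. The form is {\em metabolic} if
it has a Lagrangian, and {\em hyperbolic} if $V$ is the direct sum of two
Lagrangians. Zeeman and Sumners proved the two halves of

\begin{theorem}{\rm\cite{Ze,Su}}
\label{thm.ZS}
For every knot $K$, the knot $K\sharp(-K)$ is doubly slice. Every doubly slice
knot has a hyperbolic Seifert form.
\end{theorem}

Let $\G$ be Levine's group of Seifert forms modulo metabolic forms \cite{Le1},
and let $\DG$ be the group of Seifert forms modulo $S$-equivalence and the
addition of hyperbolic forms. The concordance class and the Seifert form of a
knot give a homomorphism
$$
\Phi\colon \DC\longrightarrow \C\times_{\G}\DG
$$
to the group of pairs with the same image in $\G$. The algebra of $\DG$ is
studied in \cite{St,BS,Le3,Or}; the kernel of $\DG\to\G$ is infinitely
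generated. What remains is the kernel of $\Phi$, and for this there has long
been a supply of candidates. Using Casson-Gordon invariants, Gilmer and
Livingston obtained

\begin{theorem}{\rm\cite{GiL}}
\label{thm.GiL}
There are slice knots with hyperbolic Seifert forms which are not doubly slice.
\end{theorem}

Finer obstructions and further examples are due to Friedl \cite{Fr}, T. Kim
\cite{Ki}, Cha-Kim \cite{CK} and, recently, Kim-Kim \cite{KK}. Meier \cite{Me}
found slice knots which are topologically but not smoothly doubly slice, and
conjectured that a family of them generates a subgroup $\BZ^\infty$ of $\DC$
\cite[Conjecture C]{Me}. Such a subgroup would lie in the kernel of $\Phi$.

On the constructive side there is {\em invertible concordance} \cite{Su}. Write
$K\le K'$ if $K'$ is the middle cross-section of a concordance from $K$ to
itself which is diffeomorphic to the product. This relation is transitive and
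is preserved by connected sum with a fixed knot. The doubly slice knots are
those with $0\le K$, where $0$ is the unknot. Garoufalidis and Levine produced
invertible concordances from the clovers, or claspers, of \cite{GGP,H}.

\begin{theorem}{\rm\cite{GL}}
\label{thm.GL}
Let $K'$ be the result of surgery on $K$ along a connected clover with simple
leaves which contains a loop and has no forks. Then $K\le K'$.
\end{theorem}

Their idea is to divide the surgery link into two halves, each trivial in the
complement of $K$, and to cap off the two halves on opposite sides of the middle
level of $S^3\times I$. This idea is our starting point.

\subsection{Statement of the results}

Our main result is that the kernel of $\Phi$ is trivial.

\begin{theorem}
\label{thm.main}
The map $\Phi\colon\DC\to\C\times_\G\DG$ is an isomorphism.
\end{theorem}

So the kernel of $\DC\to\C$ is the kernel of $\DG\to\G$, a purely algebraic
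object. For example, knots which are concordant and $S$-equivalent are doubly
concordant. Orson \cite{Or} showed that the Seifert forms of a knot with $[K]=0$
are hyperbolic. Together with Theorem \ref{thm.main} this gives: {\em $[K]=0$
if and only if $K$ is slice and has a hyperbolic Seifert form.}

We also obtain the equivalence relation generated by $\le$.

\begin{theorem}
\label{thm.inv}
For knots $K_0$ and $K_1$ the following are equivalent.
\begin{enumerate}
\item They are concordant, and their Seifert forms agree in $\DG$.
\item There is a knot $K$ with $K_0\le K$ and $K_1\le K$.
\item They are joined by a finite chain of relations $\le$ and $\ge$.
\end{enumerate}
\end{theorem}

Let $\DC^{\rm top}$ denote the locally flat version of $\DC$.

\begin{theorem}
\label{thm.top}
The kernel of $\DC\to\DC^{\rm top}$ injects into $\C$. In particular, a
smoothly slice knot which is topologically doubly slice is trivial in $\DC$.
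\end{theorem}

Thus the subgroup in Meier's conjecture is zero. This also contradicts
\cite[Theorem B]{Me}, which asserts that the subgroup is infinitely generated.
The proof given there depends on an algebraic cancellation statement, and we
give an explicit counterexample to that statement in Remark \ref{rem.Meier}.

\begin{remark}
These theorems concern the group $\DC$. They are consistent with Theorem
\ref{thm.GiL}, with \cite[Theorem A]{Me}, and with the other results above which
show that particular knots are not doubly slice. What they say is that none of
those obstructions gives a new invariant of slice knots in $\DC$.
\end{remark}

\subsection{Plan of the proof}

An observation of Casson reduces Theorem \ref{thm.main} to knots with a Seifert
surface on which some Lagrangian is represented by a slice link. We must show
that the class of such a knot depends only on the Seifert form.

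The geometric step is Lemma \ref{lem.key}. We add bands to the surface, in two
families which play the role of the two halves of the surgery link in \cite{GL}.
Surgery on a clover with a leaf on each family keeps both families trivial, so
the new knot $K'$ satisfies $K\le K'$. A $\mathrm Y$-graph has a third leaf,
which we use to keep a third link unchanged. We arrange the bands so that these
surgeries still suffice to make a fourth link slice. The last two links then
show that $K'$ is doubly slice.

The algebraic step, Lemma \ref{lem.alg}, removes the dependence on the
Lagrangian. It rests on the vanishing of $L_3(\BZ)$. Theorems \ref{thm.inv} and
\ref{thm.top} are short deductions from Theorem \ref{thm.main}.

\section{Proofs}

\subsection{Proof of Theorem \ref{thm.main}}

Let $F$ be a Seifert surface of genus $g$. Call a Lagrangian of $H_1(F)$
{\em slice} if it is spanned by $g$ disjoint simple closed curves on $F$ which
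form a slice link. If there is one, then $\bd F$ is slice, as we see by
compressing $F$ in the $4$-ball.

\begin{proposition}
\label{prop.c}
Every metabolic Seifert form $V$ is the form of a surface $F$ with a slice
Lagrangian. The class $c(V)=[\bd F]\in\DC$ does not depend on the choice of such
a surface, and it is zero if $V$ is hyperbolic.
\end{proposition}

Let us grant this for the moment. Boundary connected sum shows that
$c(V\oplus W)=c(V)+c(W)$. Any elementary enlargement of $V$, in the sense of
$S$-equivalence \cite{Le2}, is realized by adding a tube to $F$. This does not
change $\bd F$. The meridian of the tube is an unknot split from the given slice
link, so the new surface again has a slice Lagrangian. Hence $c$ is unchanged by
enlargement. A form is metabolic exactly when it vanishes in $\G$, and
$S$-equivalent forms agree in $\G$ \cite{Le1}. Therefore all the forms in the
$\DG$-class of $V$ are metabolic, and $c(V)$ depends only on that class.

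We claim that
\begin{equation}
\label{eq.slice}
[K]=c(V)\quad\text{for every slice knot $K$ and every Seifert form $V$ of $K$.}
\end{equation}
Suppose first that $K$ is ribbon. Smoothing the singularities of a ribbon disk
gives a Seifert surface whose genus is the number of singularities. The small
circles around the slits form an unlink and span a Lagrangian; see \cite{MZ}.
All Seifert forms of $K$ are $S$-equivalent, so \eqref{eq.slice} holds. For a
general slice knot $K$ we use Casson's observation that there is a ribbon knot
$R$ such that $K\sharp R$ is ribbon; see \cite{Li}. If $W$ is a Seifert form of
$R$, then
$$[K]=[K\sharp R]-[R]=c(V\oplus W)-c(W)=c(V).$$

If $\Phi[K]=0$, then $K$ is slice and $V$ vanishes in $\DG$, so $[K]=0$ by
\eqref{eq.slice}. For surjectivity, take a knot $K$ with form $V$, and a form
$W$ which equals $V$ in $\G$. Then $W\oplus(-V)$ is metabolic, so it is the form
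of a slice knot $R$ by Proposition \ref{prop.c}. The knot $K\sharp R$ is
concordant to $K$, and its form equals $W$ in $\DG$. \qed

\subsection{Proof of Proposition \ref{prop.c}}

We need three lemmas. The first contains most of the geometry and is proved in
Section \ref{sub.key}.

\begin{lemma}
\label{lem.key}
Let $X$ be a slice Lagrangian of $F$. Suppose that $H_1(F)=P_1\oplus P_2$ for
Lagrangians $P_1,P_2$ such that $X=(X\cap P_1)\oplus(X\cap P_2)$. Then
$[\bd F]=0$.
\end{lemma}

Call two Lagrangians of $V$ {\em adjacent} if their sum is a direct summand of
$V$. Every Lagrangian is adjacent to itself.

\begin{lemma}
\label{lem.adj}
If $X$ and $X'$ are adjacent Lagrangians of $V$, then $V$ is the form of a
Seifert surface on which both $X$ and $X'$ are slice.
\end{lemma}

\begin{lemma}
\label{lem.alg}
For any two Lagrangians $X,X'$ of $V$ there are a Seifert form
$M=M_1\oplus M_2$, with $M_1$ and $M_2$ Lagrangians, and a Lagrangian of the
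orthogonal sum $V\oplus M$ which is adjacent to both $X\oplus M_1$ and
$X'\oplus M_2$.
\end{lemma}

We first deduce the proposition. Its existence statement is Lemma \ref{lem.adj}
with $X'=X$.

Suppose that $F_0$ and $F_1$ both realize $(V,A)$, and that the {\em same}
Lagrangian $X$ is slice on both. Then $\bd F_0\sharp(-\bd F_1)$ bounds a surface
with form $A\oplus(-A)$ and slice Lagrangian $X\oplus X$. Define
$e\colon V\to V$ by $A(v,w)=\om(ev,w)$. Then $\om(v,ew)=\om((1-e)v,w)$. Also
$eX\sub X$, because $X$ is its own $\om$-annihilator. As usual, put
$$
P_1=\{(v,v)\mid v\in V\},\qquad P_2=\{(ev,(e-1)v)\mid v\in V\}.
$$
The form $A\oplus(-A)$ vanishes on $P_1$. It vanishes on $P_2$ because
$$
A(ev,w)+A(v,ew)-A(v,w)=\om\big((e^2+(1-e)e-e)v,w\big)=0 .
$$
Each $(x,y)\in V\oplus V$ is uniquely of the form $(w,w)+(ev,(e-1)v)$, namely
with $v=x-y$ and $w=x-ev$. If $x,y\in X$, then $v,w\in X$. So Lemma
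\ref{lem.key} applies, and $[\bd F_0]=[\bd F_1]$.

We may therefore write $c(V,X)$ for this common class. It is additive under
orthogonal sums. It vanishes if $X$ has a Lagrangian complement, by Lemma
\ref{lem.key} with $P_1=X$. By Lemma \ref{lem.adj} it takes the same value on
adjacent Lagrangians. Given any $X$ and $X'$, Lemma \ref{lem.alg} now yields
$$
c(V,X)=c(V\oplus M,X\oplus M_1)=c(V\oplus M,X'\oplus M_2)=c(V,X').
$$
Thus $c(V,X)$ is independent of $X$, and it is zero for hyperbolic $V$. \qed

\medskip
Before proving the lemmas we fix some language. A {\em band basis} of $F$
presents it as a boundary connected sum of punctured tori, the $i$th being a disk
with two bands $a_i,b_i$. The same letter denotes a band, its core circle and
its homology class, oriented so that $\om(a_i,b_i)=1$. We write $a$ for the link
$\bigcup a_i$, and similarly for other indexed families.

A {\em band clover} is a clover in $S^3-F$ which is either a single edge with
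two leaves or a $\mathrm Y$-graph, and whose leaves are meridians of bands. That
is, the leaves bound disjoint disks, with interiors missing the clover, each of
which meets $F$ in a cocore of a band. Surgery on a band clover re-embeds $F$ in
$S^3$. For a single edge the effect is a crossing change between two bands, which
can be chosen to alter their linking by either sign. For a $\mathrm Y$-graph it
is the doubled delta move of \cite{NS}, which preserves the Seifert form. The
Hopf link and the Borromean rings become trivial when a component is removed, so
we have the following standard property \cite{GGP,H}:
\begin{itemize}
\item[$(*)$] The surgery preserves the isotopy class of any subsurface of $F$
which misses the disk of at least one leaf.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{lem.adj}]
Let $W=X\cap X'$. The sum $X+X'$ is a direct summand of $V$ contained in
$W^\perp$ and of the same rank, so it equals $W^\perp$. Hence $\om$ is unimodular
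on $X/W\oplus X'/W$. Lift dual bases of these two summands to $a_j\in X$ and
$b_j\in X'$, for $j\in J$. Their $\om$-orthogonal complement is unimodular and
contains $W$ as an isotropic summand of half rank. So it has a symplectic basis
$a_i,b_i$, for $i\in I$, with the $a_i$ spanning $W$. Now $X$ is spanned by all
the $a$'s, and $X'$ by the $a_i$ $(i\in I)$ and the $b_j$ $(j\in J)$.

Start with the standard surface for the unknot having this band basis, with
unknotted and untwisted bands. Its form $A_0$ vanishes on $X$ and on $X'$, and
both are represented by unlinks. The form $A-A_0$ is symmetric, so we can realize
$A$ by adding full twists to bands and by changing crossings between bands. Since
$A-A_0$ vanishes on $X$ and $X'$, no band of either family is twisted, and no
crossing change involves two bands of the same family. By $(*)$ both links remain
trivial.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.alg}]
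The function $q(v)=A(v,v)\bmod 2$ is a quadratic refinement of $\om$. Call a
direct summand of half rank a {\em $q$-Lagrangian} if $\om$ and $q$ vanish on it.
We use the theorem $L_3(\BZ)=0$ of Kervaire and Milnor \cite{KM} in its
formulation by formations \cite[Chapter 12]{Ra}, which is the following.

\smallskip
{\em Let $X,X'$ be $q$-Lagrangians of a unimodular skew form with a quadratic
refinement. Replace $(V;X,X')$ by $(V\oplus H;X\oplus H_1,X'\oplus H_2)$, where
$H=H_1\oplus H_2$ is a direct sum of two $q$-Lagrangians of suitable rank. Then
there is a $q$-Lagrangian complementary to both.}
\smallskip

Such an $H$ underlies the hyperbolic Seifert form
$\left(\begin{smallmatrix}0&I\\0&0\end{smallmatrix}\right)$, and at the end we
can absorb it into $M$. So we may assume that $V=X\oplus Y=X'\oplus Y$ for a
$q$-Lagrangian $Y$. On $Y$ the form $A$ is symmetric and even, so
$A(y,\ti y)=D(y,\ti y)+D(\ti y,y)$ for some bilinear form $D$ on $Y$.

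Let $M_1$ and $M_2$ be copies of the lattice $V$. Write elements of $M_1$ as
$x+y$ and those of $M_2$ as $x'+y$, with $x\in X$, $x'\in X'$ and $y\in Y$.
Define $\theta$ on $M=M_1\oplus M_2$ to be zero on each summand, and set
\begin{align*}
\theta(x+y,\ti x'+\ti y)&=-A(x+y,\ti x'+\ti y)+D(y,\ti y)
&&\text{on }M_1\times M_2,\\
\theta(x'+y,\ti x+\ti y)&=-A(x'+y,\ti x+\ti y)+D(\ti y,y)
&&\text{on }M_2\times M_1 .
\end{align*}
Then $\theta-\theta^T$ pairs $M_1$ with $M_2$ by $-\om$, so $\theta$ is a Seifert
form. Let
$$
N=\{(x+x'+y,\ x+y,\ x'+y)\}\sub V\oplus M_1\oplus M_2 .
$$
The last two coordinates determine $(x,x',y)$ by a linear map, so $N$ is a direct
summand of half the rank. The value of $A\oplus\theta$ on two of its elements
expands to
$$
A(x,\ti x)+A(x',\ti x')-A(y,\ti y)+D(y,\ti y)+D(\ti y,y)=0 .
$$
Hence $N$ is a Lagrangian. Its image in
$(V\oplus M)/(X\oplus M_1)=V/X\oplus M_2$ is the graph of the projection
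$M_2\to V/X$, which is a direct summand. So $N$ is adjacent to $X\oplus M_1$.
In the same way it is adjacent to $X'\oplus M_2$.
\end{proof}

\subsection{Proof of Lemma \ref{lem.key}}
\label{sub.key}

Note first that
\begin{equation}
\label{eq.le}
K\le K'\quad\text{implies}\quad[K]=[K'].
\end{equation}
Indeed $0\le K\sharp(-K)\le K'\sharp(-K)$ by Theorem \ref{thm.ZS}, so
$K'\sharp(-K)$ is doubly slice.

Part (1) of the next lemma is the splitting argument of \cite{GL}, transferred
from surgery links to Seifert surfaces. Part (2) is a standard criterion;
compare \cite{Su}.

\begin{lemma}
\label{lem.split}
Let $F'$ be a Seifert surface.
\begin{enumerate}
\item Suppose that $F'$ is the union of a Seifert surface $F$ and disjoint
punctured tori $T_n$, each attached along an arc of $\bd F$. Let
$u_n,v_n\sub T_n$ be simple closed curves meeting transversely in one point. If
each of $u$ and $v$, framed by $F'$, is a trivial $0$-framed link in $S^3-F$,
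then $\bd F\le\bd F'$.
\item Suppose that two Lagrangians of $F'$ have bases formed by slice links $Z$
and $Q$ on $F'$, and that $Z_m$ meets $Q_n$ transversely in $\delta_{mn}$ points.
Then $\bd F'$ is doubly slice.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In $S^3\times[-1,1]$ take the union of $F\times[-1,1]$ and the
$T_n\times[-\frac12,\frac12]$. Attach $2$-handles along $u\times\{\frac12\}$,
using disks in $S^3-F$ pushed above the level $\frac12$. Attach $2$-handles along
$v\times\{-\frac12\}$ in the same way, below the level $-\frac12$. The framing
hypothesis allows us to embed the handles. Each $T_n\times[-\frac12,\frac12]$,
together with its two handles, is a $3$-ball attached to $F\times[-1,1]$ along a
disk in $\bd F\times[-1,1]$. So the side of the resulting $3$-manifold is an
annulus isotopic to $\bd F\times[-1,1]$. It meets the level $0$ in $\bd F'$.

(2) Thicken $F'$ in the direction normal to $S^3\sub S^4$. Attach $2$-handles
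along slice disks for $Z$ in one hemisphere, and for $Q$ in the other. The result
is an embedded $3$-ball whose boundary meets $S^3$ in $\bd F'$.
\end{proof}

\begin{lemma}
\label{lem.basis}
Let $X$ be a slice Lagrangian of $F$, and let $x_i,y_i$ be a symplectic basis of
$H_1(F)$ with all $x_i\in X$. Then this basis is represented by a band basis
$a_i,b_i$ in which $a$ is a slice link.
\end{lemma}

\begin{proof}
The curves of the given slice link are $0$-framed by $F$. So sliding one over
another within $F$ again gives a slice link: use a parallel copy of a slice disk.
Slides and changes of orientation realize every change of basis of $X$, so we can
arrange that $a_i$ represents $x_i$. Complete $a$ to a band basis. Then
$y_i-b_i=\sum_j s_{ij}a_j$ for a symmetric matrix $(s_{ij})$. This difference is
removed by Dehn twists about the $a_i$ and about curves disjoint from $a$ in the
classes $a_i+a_j$.
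\end{proof}

We now describe the surface $F'$ abstractly. Let $F$ have a band basis
$a^0_i,b^0_i$. We enlarge each of its punctured tori to a surface of genus three,
dropping the index $i$ for the moment. Mark points $1,\dots,14$ in cyclic order
on the boundary of the disk. Let $1,2$ lie in one foot of the band $a^0$, let
$8,9$ lie in the other, and let $3$ and $10$ lie in the feet of $b^0$. Attach
four new bands orientably:
$$
b^2\text{ at }4,6,\qquad a^2\text{ at }5,7,\qquad
b^1\text{ at }11,13,\qquad a^1\text{ at }12,14 .
$$
Run two parallel strands through $a^0$, from $1$ to $9$ and from $2$ to $8$, and
one strand through each of the other five bands. Close these strands up by the
following seven chords of the disk, no two of which cross:
$$
\alpha^1\colon\ (14,1),(9,12);\qquad
\alpha^2\colon\ (2,5),(7,8);\qquad
\beta\colon\ (3,4),(6,13),(10,11).
$$
We get three disjoint simple closed curves. Orient $a^k$ so that
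$\alpha^k=a^0+a^k$ in homology, and $b^k$ so that $\om(a^k,b^k)=1$. Disjointness
then forces $\beta=b^0-b^1-b^2$, once $\beta$ is oriented along $b^0$. The core
$a^0$, drawn between its two strands, meets $\beta$ once and misses $\alpha^1$
and $\alpha^2$. Draw the cores $b^1$ and $b^2$ along chords cutting off only the
points $12$ and $5$ respectively. Then $b^k$ meets $\alpha^k$ once and misses the
other two curves.

Restoring the index $i$, we have four links on $F'$:
$$
u=a^1\cup b^2,\qquad v=a^2\cup b^1,\qquad
Z=\alpha^1\cup\alpha^2\cup\beta,\qquad Q=a^0\cup b^1\cup b^2 .
$$
The links $u,v$ lie on $F'$ as in Lemma \ref{lem.split}(1), and $Z,Q$ meet as in
Lemma \ref{lem.split}(2). The point of the arrangement is that $\beta_i$ runs
over a band of $u$, a band of $v$, and a band which $Q$ does not use.

\begin{lemma}
\label{lem.build}
Suppose that $a^0$ is a slice link spanning a Lagrangian of the form $A$ of $F$,
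and that $A(b^0_i,b^0_j)=D_{ij}+D_{ji}$ for an integer matrix $D$. Then $F'$ has
an embedding in $S^3$ extending that of $F$, with Seifert form $A'$, such that:
\begin{enumerate}
\item $\bd F\le\bd F'$;
\item $Z$ is a slice link and spans a Lagrangian;
\item $A'$ vanishes on the span of $u$ and on the span of $v$, both spans are
orthogonal to $H_1(F)$, and
$$A'(b^1_i,b^2_j)=-D_{ij},\qquad A'(a^2_i,b^2_j)=A(a^0_i,b^0_j);$$
\item if $D=0$, then $Q$ is also a slice link and spans a Lagrangian.
\end{enumerate}
\end{lemma}

\begin{proof}
Begin by embedding the new punctured tori in small disjoint balls along $\bd F$,
with unknotted and untwisted bands. Then $u$ and $v$ are trivial $0$-framed links
in $S^3-F$. The links $Q$, $a^0\cup a^1$ and $a^0\cup a^2$ are split unions of
$a^0$ with unlinks, hence slice. The link $\alpha^k$ is obtained from
$a^0\cup a^k$ by slides and deletion of components, so it is slice too.

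Call a band clover {\em admissible} if it has one leaf on a band of $u$ and
another on a band of $v$. By $(*)$, surgery on it preserves the isotopy class of
$F'$ with the $v$-bands removed, and also that of $F'$ with the $u$-bands removed.
So after any sequence of admissible surgeries, $F$ is unchanged up to isotopy,
$u$ and $v$ are still trivial $0$-framed links in $S^3-F$, and each $\alpha^k$ is
still slice. In particular (1) holds, by Lemma \ref{lem.split}(1).

We will use the following observation. Each of the bands
$a^1_i,a^2_i,b^0_i,b^1_i,b^2_i$ carries exactly one strand of $Z$. A crossing
change or delta move on the link $Z$ is surgery on an edge or a $\mathrm Y$-graph
whose leaves are meridians of $Z$. Slide the leaves along $Z$ to distinct bands
from this list, and make them encircle those bands. The edges may still pierce
$F'$. But $F'-Z$ is connected, so every component of the complement in $F'$ of
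$Z$ and the leaf disks reaches $\bd F'$. Hence we can push the edges off $F'$ by
an isotopy in $S^3-Z$. The move on $Z$ is then induced by a band clover with its
leaves on the chosen bands.

{\em Step 1.} Change crossings between the bands $b^1_i$ and $b^2_j$ until their
linking number is $-D_{ij}$. These surgeries are admissible. Afterwards
\begin{equation}
\label{eq.beta}
A'(\beta_i,\beta_j)=A(b^0_i,b^0_j)-D_{ij}-D_{ji}=0 .
\end{equation}

{\em Step 2.} Turn $Z$ into the split union of its sublinks $\alpha^1$, $\alpha^2$
and $\beta$ by crossing changes between different sublinks. Realize a change
between $\alpha^1_i$ and $\alpha^2_j$ on the bands $a^1_i$ and $a^2_j$. Realize
one between $\alpha^k_i$ and $\beta_j$ on the bands $a^k_i$ and $b^k_j$. These
surgeries are admissible. They do not alter the pairings among the $b$'s, so
\eqref{eq.beta} persists.

{\em Step 3.} A link whose pairwise linking numbers vanish can be turned into the
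unlink by delta moves \cite{Ma,MN}. Apply this to $\beta$, within a ball which
misses $\alpha^1\cup\alpha^2$. Realize each move by a $\mathrm Y$-graph with one
leaf on a band of $b^0$, one on a band of $b^1$ and one on a band of $b^2$. If all
three leaves lie on one component, we assign them to its three bands in their
cyclic order, so that no leaf has to pass another. These surgeries are admissible
and preserve $A'$.

Now $Z$ is the split union of $\alpha^1$, $\alpha^2$ and an unlink, so it is
slice and its linking numbers vanish. The framings of the $\alpha^k_i$ have not
changed from $0$, and those of the $\beta_i$ are $0$ by \eqref{eq.beta}. This
proves (2).

No crossing change involved a band of $F$, or two bands of $u$, or two bands of
$v$. Together with Step 1, this gives all of (3) except the last formula. That
formula follows from
$$0=A'(\alpha^2_i,\beta_j)=A(a^0_i,b^0_j)-A'(a^2_i,b^2_j).$$

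Finally, suppose that $D=0$. Then Step 1 is empty. Each clover in Step 2 has a
leaf on $a^1$ or $a^2$, and each clover in Step 3 has a leaf on $b^0$. The link
$Q$ uses none of these bands, so by $(*)$ it is unchanged as a framed link. This
proves (4).
\end{proof}

We can now prove Lemma \ref{lem.key}, by applying Lemma \ref{lem.build} twice.

Suppose first that $X=P_1$. By Lemma \ref{lem.basis}, choose a band basis with
$a^0$ a slice link spanning $P_1$ and with $b^0$ spanning $P_2$. Apply Lemma
\ref{lem.build} with $D=0$. The knot $\bd F'$ is doubly slice by Lemma
\ref{lem.split}(2), so $[\bd F]=0$ by \eqref{eq.le}.

In general, extend a basis of $X\cap P_1$ to one of $P_1$, and take the
$\om$-dual basis of $P_2$. The annihilator of $X\cap P_1$ in $P_2$ is $X\cap P_2$,
since the latter is a direct summand of it of the same rank. So Lemma
\ref{lem.basis} gives a band basis, indexed by a disjoint union $I\sqcup J$, such
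that $a^0$ is a slice link spanning $X$ and
$$
P_1=\langle a^0_i,\ b^0_j\rangle,\qquad P_2=\langle b^0_i,\ a^0_j\rangle
\qquad(i\in I,\ j\in J).
$$
The symmetric matrix $A(b^0_k,b^0_l)$ vanishes on $I\times I$ and on $J\times J$.
Put $D_{ij}=A(b^0_i,b^0_j)$ for $(i,j)\in I\times J$, let all other entries of $D$
be zero, and apply Lemma \ref{lem.build}. Let $P\sub H_1(F')$ be spanned by
$$
a^0_i,\ b^1_i,\ b^2_i\quad(i\in I)\qquad\text{and}\qquad
b^0_j,\ b^1_j,\ a^2_j\quad(j\in J).
$$
For each index, the three listed classes and $\alpha^1,\alpha^2,\beta$ form a
basis of the homology of the corresponding genus three piece. So $P$ is
complementary to the span of $Z$.

We check that $A'$ vanishes on $P$. The form $\om$ does, so the order of the
arguments is immaterial. The listed classes which come from $F$ span $P_1$ and
are orthogonal to the others. Of the others, the $b^2_i$ belong to $u$, while the
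$b^1_k$ and the $a^2_j$ belong to $v$. By Lemma \ref{lem.build}(3), the only
pairings left to check are
$$
A'(b^1_k,b^2_i)=-D_{ki}=0,\qquad A'(a^2_j,b^2_i)=A(a^0_j,b^0_i)=0 .
$$
The first vanishes because $i\notin J$, and the second because both classes lie
in $P_2$.

Thus $F'$ has a slice Lagrangian with a Lagrangian complement. By the case
already treated, $[\bd F']=0$, and so $[\bd F]=0$ by \eqref{eq.le}. \qed

\subsection{Proof of Theorems \ref{thm.inv} and \ref{thm.top}}

If (1) of Theorem \ref{thm.inv} holds, Theorem \ref{thm.main} gives doubly slice
knots $J_0,J_1$ with $K_0\sharp J_0=K_1\sharp J_1$. Call this knot $K$. Since
$0\le J_i$, we have $K_i\le K$, which is (2). Clearly (2) implies (3), and (3)
implies (1) by \eqref{eq.le}.

For Theorem \ref{thm.top}, recall that the Seifert form also defines a
homomorphism $\DC^{\rm top}\to\DG$ \cite{Or,Me}. So a class in the kernel of
$\DC\to\DC^{\rm top}$ vanishes in $\DG$. If it also vanishes in $\C$, it is zero
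by Theorem \ref{thm.main}. \qed

\medskip
Two remarks conclude the paper. The first explains the conflict with \cite{Me},
whose results we number as in the arXiv version.

\begin{remark}
\label{rem.Meier}
Meier considers finite abelian groups equipped with a linking form and a rational
valued function, which in his application records correction terms. Such a triple
is hyperbolic if the group is the direct sum of two subgroups on which the form
and the function vanish. His Corollary 3.8 asserts that if $\mathcal A$ and
$\mathcal A\oplus\mathcal B$ are hyperbolic and the homogeneous $p$-components of
$\mathcal B$ have rank at most four, then $\mathcal B$ is hyperbolic. He shows by
an example that this fails in larger rank. The four links above show that it
already fails in rank two.

Let $p$ be an odd prime. Let $B$ be the hyperbolic plane over $\BZ/p$ with
isotropic basis $a^0,b^0$. Let $g$ be any function on $B$ with $g(-w)=g(w)$ which
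vanishes on $\langle a^0\rangle$ but not on $\langle b^0\rangle$. Then
$\mathcal B=(B,g)$ is not hyperbolic, since these are the only two isotropic
lines. Let $E$ be the sum of three copies of $-B$, with bases $a^k,b^k$ for
$k=0,1,2$. Put $M_1=\langle a^1,b^2\rangle$ and $M_2=\langle a^2,b^1\rangle$.
Define $f(w+m)=-g(w)$ for $w\in\langle a^0,b^0\rangle$ and $m\in M_1\cup M_2$, and
let $f=0$ elsewhere. Then $f$ vanishes on the complementary isotropic subspaces
$$
\langle a^0+a^1,\ a^0+a^2,\ b^0-b^1-b^2\rangle\qquad\text{and}\qquad
\langle a^0,b^1,b^2\rangle ,
$$
because an element of either which has the form $w+m$ has
$w\in\langle a^0\rangle$. So $\mathcal A=(E,f)$ is hyperbolic. So is
$\mathcal A\oplus\mathcal B$, by means of the subspaces
$\{(w+m,w)\mid m\in M_1\}$ and $\{(w+m,-w)\mid m\in M_2\}$. The proof in
\cite{Me} uses the claim that four metabolizers of $B$, obtained from the two
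splittings, span $B$. Here all four equal $\langle a^0\rangle$.
\end{remark}

\begin{remark}
We do not know whether the analogue of Theorem \ref{thm.main} holds for
$\DC^{\rm top}$. The obstacle is the reduction to ribbon knots in the proof of
\eqref{eq.slice}: Casson's observation uses a Morse function on the slice disk,
and is not available for locally flat disks.
\end{remark}

\begin{thebibliography}{GGP}

\bibitem[BS]{BS} E. Bayer-Fluckiger and N. Stoltzfus, {\em Stably hyperbolic
$\varepsilon$-Hermitian forms and doubly sliced knots}, J. Reine Angew. Math.
{\bf 368} (1986).

\bibitem[CK]{CK} J. C. Cha and T. Kim, {\em Unknotted gropes, Whitney towers, and
doubly slicing knots}, Trans. Amer. Math. Soc. {\bf 371} (2019).

\bibitem[Fo]{Fo} R. H. Fox, {\em Some problems in knot theory}, in Topology of
3-manifolds and related topics, Prentice-Hall (1962).

\bibitem[Fr]{Fr} S. Friedl, {\em Eta invariants as sliceness obstructions and
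their relation to Casson-Gordon invariants}, Algebr. Geom. Topol. {\bf 4} (2004).

\bibitem[GGP]{GGP} S. Garoufalidis, M. Goussarov and M. Polyak, {\em Calculus of
clovers and finite type invariants of 3-manifolds}, Geom. Topol. {\bf 5} (2001).

\bibitem[GL]{GL} S. Garoufalidis and J. Levine, {\em Concordance and 1-loop
clovers}, Algebr. Geom. Topol. {\bf 1} (2001) 687--697.

\bibitem[GiL]{GiL} P. Gilmer and C. Livingston, {\em On embedding 3-manifolds in
4-space}, Topology {\bf 22} (1983).

\bibitem[H]{H} K. Habiro, {\em Claspers and finite type invariants of links},
Geom. Topol. {\bf 4} (2000).

\bibitem[KM]{KM} M. Kervaire and J. Milnor, {\em Groups of homotopy spheres I},
Ann. of Math. {\bf 77} (1963).

\bibitem[KK]{KK} S.-G. Kim and T. Kim, {\em Doubly slicing knots and embedding
3-manifolds in 4-manifolds}, arXiv:2602.04334.

\bibitem[Ki]{Ki} T. Kim, {\em New obstructions to doubly slicing knots}, Topology
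{\bf 45} (2006) 543--566.

\bibitem[Le1]{Le1} J. Levine, {\em Knot cobordism groups in codimension two},
Comment. Math. Helv. {\bf 44} (1969).

\bibitem[Le2]{Le2} J. Levine, {\em An algebraic classification of some knots of
codimension two}, Comment. Math. Helv. {\bf 45} (1970).

\bibitem[Le3]{Le3} J. Levine, {\em Metabolic and hyperbolic forms from knot
theory}, J. Pure Appl. Algebra {\bf 58} (1989).

\bibitem[Li]{Li} C. Livingston, {\em A survey of classical knot concordance}, in
Handbook of knot theory, Elsevier (2005); arXiv:math/0307077.

\bibitem[Ma]{Ma} S. Matveev, {\em Generalized surgeries of three-dimensional
manifolds and representations of homology spheres}, Mat. Zametki {\bf 42} (1987).

\bibitem[Me]{Me} J. Meier, {\em Distinguishing topologically and smoothly doubly
slice knots}, J. Topol. {\bf 8} (2015); arXiv:1401.1161.

\bibitem[MZ]{MZ} M. Miller and A. Zupan, {\em Equivalent characterizations of
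handle-ribbon knots}, Comm. Anal. Geom. {\bf 31} (2023).

\bibitem[MN]{MN} H. Murakami and Y. Nakanishi, {\em On a certain move generating
link-homology}, Math. Ann. {\bf 284} (1989).

\bibitem[NS]{NS} S. Naik and T. Stanford, {\em A move on diagrams that generates
$S$-equivalence of knots}, J. Knot Theory Ramifications {\bf 12} (2003).

\bibitem[Or]{Or} P. Orson, {\em Double $L$-groups and doubly slice knots},
Algebr. Geom. Topol. {\bf 17} (2017); arXiv:1508.01048.

\bibitem[Ra]{Ra} A. Ranicki, {\em Algebraic and geometric surgery}, Oxford
University Press (2002).

\bibitem[St]{St} N. Stoltzfus, {\em Algebraic computations of the integral
concordance and double null concordance group of knots}, Lecture Notes in Math.
{\bf 685}, Springer (1978).

\bibitem[Su]{Su} D. Sumners, {\em Invertible knot cobordisms}, Comment. Math.
Helv. {\bf 46} (1971).

\bibitem[Ze]{Ze} E. C. Zeeman, {\em Twisting spun knots}, Trans. Amer. Math. Soc.
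{\bf 115} (1965).

\end{thebibliography}

\end{document}
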